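# On Undecidability of Modules over Wild Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the first-order theory of modules over any wild finite-dimensional algebra over an infinite field is undecidable. For these fields, this settles the implication "wild implies undecidable" of Prest's conjecture, which was known for finitely controlled wild algebras. The theory of finite-dimensional modules is undecidable as well. More precisely, for a wild algebra $A$ and any finite-dimensional algebra $B$, we construct an exact functor $F$ from $B$-modules to $A$-modules and an interpretation functor $H$ in the other direction such that $HF(W)\cong W^{\rho}$, where $\rho\geq1$ is fixed. The construction resembles the source-sink compression of 2D persistence modules.

**Keywords:** Wild representation type, Decidability, Interpretation functors, Intervals

**MSC 2020:** 16G60, 03C60, 03D35

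## 1. Introduction

By Drozd's theorem [7, 6], a finite-dimensional algebra over an algebraically closed field is either tame or wild. The modules over a wild algebra contain a copy of the classification problem for pairs of matrices, and for this reason they are regarded as unclassifiable.

Logic offers a precise form of this statement. The first-order theory of modules over the free algebra $K\langle x,y\rangle$ is undecidable, because it encodes the word problem for groups [2]. Prest conjectured that a finite-dimensional algebra has an undecidable theory of modules exactly when it is wild (see [17, Chapter 17] and [10]).

The definition of wildness does not immediately give undecidability. It supplies a functor that keeps non-isomorphic modules non-isomorphic, but this functor need not be full, and it comes with no formulas that recover a module from its image. Earlier results therefore assume that the extra morphisms are absent [18] or factor through sums of copies of one fixed module [11].

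In this work, we make no assumption on the extra morphisms. Let $A$ be a wild algebra over an infinite field and let $B$ be any finite-dimensional algebra. We embed $B$-modules into $A$-modules so that each module can be recovered by formulas, up to a fixed number of copies (Theorem 5.3). It follows that the theory of all $A$-modules and the theory of finite-dimensional $A$-modules are both undecidable (Theorem 6.2). Over algebraically closed fields, we also obtain a characterization of wildness by interpretation functors (Corollary 5.4).

The idea is as follows. Wildness gives a functor $\Phi$ from $K[t_1,t_2]$-modules to $A$-modules. We show that near a general point of the plane, $\Phi(T)$ carries definable operators that agree with $t_1,t_2$ up to nilpotent errors (Section 3). We have no control over these errors except for a bound on their order.

To remove them we use a construction resembling the *source-sink compression* of Asashiba, Escolar, Nakashima and Yoshiwaki [1], which keeps only the sources and sinks of a staircase-shaped interval in the 2D grid. We take $T$ to be supported on a large staircase and store the action of $B$ in the maps from its source to its sinks. Suitable monomials in the perturbed operators then see only these maps, and every unwanted term falls outside the staircase (Key Lemma 4.4).

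We do not prove the converse implication "tame implies decidable", and we do not treat finite fields.

The paper is arranged as follows. Section 2 collects background. Section 3 studies a bimodule attached to a two-parameter family, and Section 4 develops the compression. In Section 5 we construct the interpretation functor, and in Section 6 we deduce undecidability.

### 1.1. Related literature

Prest [18] proved undecidability for strictly wild algebras. The closest work to ours is that of Gregory and Prest [11]. They conjecture that every representation embedding has an inverse interpretation functor on its image, and note that this would make every wild algebra undecidable. They prove this for *finitely controlled* embeddings. For such an embedding, the morphisms between embedded modules are those coming from the source category, plus a complement consisting of the radical morphisms that factor through sums of copies of a fixed finite-dimensional module. See [12] for controlled wildness in general. To our knowledge, undecidability has not been established without a hypothesis of this kind. Table 1 compares the two approaches.

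**Table 1.** Hypotheses and conclusions.

| | This work | Gregory and Prest [11] |
|---|---|---|
| (1) Given functor | reflects isomorphism classes | finitely controlled embedding |
| (2) Functor inverted | a composite with the given one | the given one |
| (3) Module recovered | $W^\rho$ | $W$ |
| (4) Algebras covered | all wild, over infinite fields | finitely controlled wild |

Rows (2) and (3) show that we obtain undecidability without deciding their conjecture on arbitrary embeddings. On the tame side, Gregory [10] proved decidability for tubular algebras. Enomoto [8] has recently studied representation embeddings for representation-infinite algebras, in connection with the third Brauer–Thrall conjecture. We do not use these two works.

From [1] we take the terminology of staircase intervals and their compression to essential vertices. The Möbius inversion in that paper plays no role here. Encoding arbitrary operators in a commuting nilpotent pair goes back to Gelfand and Ponomarev [9], and the reduction from the word problem is the one used by Baur [2]. The new ingredients are Proposition 3.2 and the use of a staircase to eliminate unknown nilpotent errors.

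## 2. Background

Throughout, $K$ is an infinite field, and $A$ and $B$ are nonzero finite-dimensional $K$-algebras. Modules are left modules unless stated otherwise, and $K$ acts centrally on all bimodules. We write $\operatorname{Mod}A$ for the category of all $A$-modules and put $S:=K[t_1,t_2]$. For $\lambda\in\mathbb N^2$ we use the usual multi-index notation, with $|\lambda|=\lambda_1+\lambda_2$ and the componentwise order.

### 2.1. Representation theory

**Definition 2.1.** The algebra $A$ is *wild* if there is an $A$-$K\langle x,y\rangle$-bimodule $X'$, free of finite rank on the right, such that $X'\otimes_{K\langle x,y\rangle}-$ preserves indecomposability and reflects isomorphism classes of finite-dimensional modules.

We need only the following part of this property.

**Definition 2.2.** A *separating family* for $A$ is an $A$-$S$-bimodule $X$, free of finite rank over $S$, such that the functor $\Phi:=X\otimes_S-$ satisfies
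$$\Phi T\cong\Phi T'\ \Longrightarrow\ T\cong T'$$
for all finite-dimensional $S$-modules $T$ and $T'$.

**Lemma 2.3.** *Every wild algebra has a separating family.*

*Proof.* Regard $S$ as a quotient of $K\langle x,y\rangle$ and take $X=X'\otimes_{K\langle x,y\rangle}S$. ∎

For a separating family $X$, the functor $\Phi$ is exact and $X\ne0$. The dual $X^\vee:=\operatorname{Hom}_S(X,S)$ is an $S$-$A$-bimodule. Since $\Phi T\cong\operatorname{Hom}_S(X^\vee,T)$, we have a natural isomorphism
$$\operatorname{Hom}_S(X^\vee\otimes_AY,\,T)\cong\operatorname{Hom}_A(Y,\,\Phi T).\tag{2.1}$$

### 2.2. Interpretation functors

We refer to [17, 19] for this subsection. The language of $A$-modules has the symbols $0$ and $+$, and one function symbol for each scalar in $A$. A *pp formula* $\varphi$ is a finite system of homogeneous $A$-linear equations in which some variables are existentially quantified. It defines a subspace $\varphi(Y)\subseteq Y^n$ for each module $Y$.

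A *pp-sort* is a functor $Y\mapsto\varphi(Y)/\psi(Y)$, where $\varphi,\psi$ are pp formulas with $\psi(Y)\subseteq\varphi(Y)$ for all $Y$. A *definable map* between pp-sorts is a natural transformation whose graph is given by a pp formula. We use two standard facts.

1. Finite direct sums of pp-sorts are pp-sorts, and so are the kernels and images of definable maps. Restrictions, composites and $K$-linear combinations of definable maps are definable.
2. If $V$ is a finite-dimensional right $A$-module, then $V\otimes_A-$ is a pp-sort. A homomorphism $V\to V'$ of such modules induces a definable map.

For (2), a finite free presentation of $V$ expresses $V\otimes_AY$ as the cokernel of a matrix over $A$, and a homomorphism lifts to a matrix between the free covers.

**Definition 2.4.** An *interpretation functor* is a $K$-linear functor $H:\operatorname{Mod}A\to\operatorname{Mod}B$ whose underlying vector space is a pp-sort on which each element of $B$ acts by a definable map.

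Such a functor preserves finite-dimensionality. It also translates each sentence $\sigma$ about $B$-modules into a sentence $\sigma^H$ about $A$-modules such that
$$Y\models\sigma^H\iff H(Y)\models\sigma.\tag{2.2}$$
One replaces variables by tuples satisfying $\varphi$, equality by congruence modulo $\psi$, and scalars by their defining formulas. If the scalars in $\sigma$ are taken from a fixed finite set, the translation is computable and uses only a fixed finite set of scalars from $A$.

### 2.3. Generic freeness

**Theorem 2.5** (Grothendieck; see [16, Theorem 24.1]). *Let $R$ be a noetherian domain, $R'$ a finitely generated commutative $R$-algebra, and $M$ a finitely generated $R'$-module. Then the localization $M_h$ is free over $R_h$ for some $0\neq h\in R$.*

We also need the following variant, a special case of [13, Lemma 8.1].

**Lemma 2.6.** *In this setting, let $M'\subseteq M$ be a finitely generated $R$-submodule. Then $(M/M')_h$ is free over $R_h$ for some $0\ne h\in R$.*

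*Proof.* After a first localization, $M$ is free. Then $M'$ lies in the span $M_1$ of finitely many basis elements. Apply Theorem 2.5 to the finitely generated $R$-module $M_1/M'$. ∎

## 3. Torsion along the diagonal

In Sections 3–5 we fix a separating family $X$ for $A$. Put
$$C:=X^\vee\otimes_AX.$$
The ring $S$ acts on each of the two factors. We write $z_1,z_2$ for the actions of its variables on $X^\vee$, and keep $t_1,t_2$ for their actions on $X$. As a quotient of $X^\vee\otimes_KX$, the module $C$ is finitely generated over $K[z_1,z_2,t_1,t_2]$.

Ranks, localizations and tensor products of $C$ and its subquotients over $S$ always refer to the action through $t$. For an $S$-module $T$ we then have
$$X^\vee\otimes_A\Phi T=C\otimes_ST.$$
On this space, the operators $z_i$ depend only on the $A$-module $\Phi T$. The operators $t_i$ are the ones we would like to recover. To compare them, set
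$$N_i:=z_i-t_i,\qquad J:=(N_1,N_2),$$
$$C_0:=\{c\in C\mid J^rc=0\text{ for some }r\},\qquad \overline C:=C/C_0.$$
By noetherianity, a single power of $J$ kills $C_0$. Hence $C_0$ is finitely generated over $S$.

For $a\in K^2$, let $\mathfrak m_a\subset S$ be the maximal ideal of $a$ and put $K_a:=S/\mathfrak m_a$. We call an $S$-module *local at $a$* if it is killed by a power of $\mathfrak m_a$. Such a module is an $S_h$-module whenever $h(a)\neq0$.

**Lemma 3.1.** *There exist $f\in J$ and $0\ne h_0\in S$ with the following properties. The module $(C_0)_{h_0}$ is free over $S_{h_0}$. If $h_0(a)\neq0$ and $T$ is local at $a$, then*
$$0\to C_0\otimes_ST\to C\otimes_ST\to\overline C\otimes_ST\to0$$
*is exact, and $f$ acts injectively on $\overline C\otimes_ST$.*

*Proof.* No nonzero element of $\overline C$ is killed by $J$. Thus $J$ lies in none of the finitely many associated primes of $\overline C$. By prime avoidance, some $f\in J$ acts injectively on $\overline C$.

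By Theorem 2.5, choose $h_0$ so that $C_0$, $\overline C$ and $\overline C/f\overline C$ become free after inverting $h_0$. The exact sequences
$$0\to C_0\to C\to\overline C\to0,\qquad 0\to\overline C\xrightarrow{f}\overline C\to\overline C/f\overline C\to0$$
then split over $S_{h_0}$. They therefore remain exact after tensoring with $T$. ∎

The next proposition is the only place where we use that $\Phi$ reflects isomorphism classes.

**Proposition 3.2.** *The $S$-module $C_0$ has positive rank.*

*Proof.* Suppose that the rank is zero, so that $(C_0)_{h_0}=0$. Since $K$ is infinite, there is $a\in K^2$ with $h_0(a)\neq0$. Put
$$Y:=\Phi K_a\neq0,\qquad P:=X^\vee\otimes_AY=C\otimes_SK_a.$$
We regard $P$ as a finitely generated $S$-module through $z$, as in (2.1). The element $f$ acts on $P$ as the polynomial $g:=f(z,a)$, which lies in $\mathfrak m_a$ because $f\in J$. By Lemma 3.1, $g$ acts injectively on $P$.

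Let $\varepsilon:P\to K_a$ correspond to $\mathrm{id}_Y$ under (2.1). It is nonzero and hence surjective. Let $\mathcal E\supseteq K_a$ be an injective hull over $S$. Since $g:P\to P$ is injective, there is an $S$-linear map $\psi:P\to\mathcal E$ with
$$\psi(gv)=\varepsilon(v)\qquad(v\in P).$$
Every element of $\mathcal E$ is killed by a power of $\mathfrak m_a$ [16, Theorem 18.4]. So the finitely generated module $T:=\psi(P)$ is finite-dimensional. Multiplication by $g$ gives a surjection $g_T:T\to K_a$ with $g_T\psi=\varepsilon$.

Under (2.1), $\psi$ corresponds to a map $\widetilde\psi:Y\to\Phi T$, and naturality gives $\Phi(g_T)\widetilde\psi=\mathrm{id}_Y$. Since $\Phi$ is exact, it follows that
$$\Phi T\cong\Phi(K_a\oplus\ker g_T).$$
As $X$ is separating, $T\cong K_a\oplus\ker g_T$. But a nonzero submodule of $\mathcal E$ has simple socle, so $\ker g_T=0$. Thus $T\cong K_a$ and $gT=0$, which contradicts the surjectivity of $g_T$. ∎

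Consequently, the set of $\gamma\in\mathbb N^2$ for which $N^\gamma C_0$ has positive rank is finite and nonempty.

**Definition 3.3.** Fix an element $\alpha$ of this set of largest total degree, and put
$$\ell:=|\alpha|,\qquad\rho:=\operatorname{rank}_S N^\alpha C_0\geq1.$$

We replace $h_0$ by a nonzero multiple so that $(C_0/N^\alpha C_0)_{h_0}$ is also free. Lemma 3.1 remains valid.

**Lemma 3.4.** *Suppose that $h_0(a)\neq0$.*

1. *If $T$ is local at $a$ and $|\gamma|>\ell$, then $N^\gamma$ acts as zero on $C_0\otimes_ST$.*
2. *The space $E_a:=N^\alpha(C_0\otimes_SK_a)$ has dimension $\rho$.*

*Proof.* For $|\gamma|>\ell$, the module $N^\gamma(C_0)_{h_0}$ is a torsion submodule of a free module, so it is zero. This proves (1).

For (2), the space $C_0\otimes_SK_a$ has dimension $\operatorname{rank}C_0$. The cokernel of $N^\alpha$ on it is $(C_0/N^\alpha C_0)\otimes_SK_a$, which has dimension $\operatorname{rank}C_0-\rho$. ∎

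## 4. Compression

We now fix the algebra $B$ and a basis $b_1,\dots,b_m$ of it. For a point $a\in K^2$ we write
$$u_i:=t_i-a_i,\qquad\zeta_i:=z_i-a_i=u_i+N_i.$$

### 4.1. Essential vertices

Choose an integer $q>\ell$. If $K$ has characteristic $p>0$, choose $q$ to be a power of $p$. Put
$$\mu_j:=\bigl(jq,\ (m+1-j)q\bigr)\quad(1\le j\le m),\qquad D:=(m+1)q,\qquad L:=D+\ell+1,$$
$$I:=\{\nu\in\mathbb N^2\mid\nu\le\mu_j\text{ for some }j\}.$$
The staircase $I$ is an interval of the commutative grid in the sense of [1]. Its *essential vertices* are its unique source $0$ and its sinks $\mu_1,\dots,\mu_m$. Let $I^\circ$ be $I$ with the sinks removed. The sinks have total degree $D$, and the vertices of $I^\circ$ have smaller degree.

**Example 4.1.** For $m=q=2$ the staircase is shown below, with its essential vertices marked $\circledast$.
$$\begin{matrix}
\bullet&\bullet&\circledast&&\\
\bullet&\bullet&\bullet&&\\
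\bullet&\bullet&\bullet&\bullet&\circledast\\
\bullet&\bullet&\bullet&\bullet&\bullet\\
\circledast&\bullet&\bullet&\bullet&\bullet
\end{matrix}$$

Given a $B$-module $W$, we place a copy of $W$ at each vertex of $I$, twist the arrows into the sink $\mu_j$ by $b_j$, and identify all the sinks.

**Definition 4.2.** For a $B$-module $W$, let
$$T_a(W):=\Bigl(\bigoplus_{\nu\in I^\circ}We_\nu\Bigr)\oplus We_\infty,$$
where the $e_\nu$ and $e_\infty$ are formal symbols. With $\epsilon_1=(1,0)$ and $\epsilon_2=(0,1)$, define $u_i(we_\infty):=0$ and
$$u_i(we_\nu):=\begin{cases}we_{\nu+\epsilon_i}&\text{if }\nu+\epsilon_i\in I^\circ,\\ (b_jw)e_\infty&\text{if }\nu+\epsilon_i=\mu_j,\\ 0&\text{if }\nu+\epsilon_i\notin I.\end{cases}$$
Let $\mathrm{pr}:T_a(W)\to W$ take the coefficient of $e_0$, and let $\mathrm{in}:W\to T_a(W)$ send $w$ to $we_\infty$.

**Lemma 4.3.** *The operators $u_1,u_2$ commute and make $T_a(W)$ an $S$-module that is local at $a$. Moreover,*
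$$u^\lambda=0\quad\text{for }\lambda\notin I,\qquad\qquad u^{\mu_j}=\mathrm{in}\circ b_j\circ\mathrm{pr}.$$

*Proof.* Let $\lambda\neq0$. Apply $\lambda_1$ factors $u_1$ and $\lambda_2$ factors $u_2$, in any order, to $we_\nu$.

If $\nu+\lambda\in I$, then all vertices visited before the last lie in $I^\circ$. The result is $we_{\nu+\lambda}$ if $\nu+\lambda\in I^\circ$, and $(b_jw)e_\infty$ if $\nu+\lambda=\mu_j$. If $\nu+\lambda\notin I$, the result is zero. In no case does it depend on the order, and every such product kills $We_\infty$.

The formulas follow because $I$ is closed downwards, and because $\nu+\mu_j\in I$ only for $\nu=0$. ∎

The maps $\mathrm{pr}$ and $\mathrm{in}$ are $S$-linear when $W$ is regarded as a module killed by $\mathfrak m_a$. The maps $u^{\mu_j}$ are the arrows of the source-sink compression along $I$, and by Lemma 4.3 they retain the whole action of $B$.

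### 4.2. Compression and nilpotent errors

We show that these maps can be read off from the operators $\zeta_i$ alone.

**Lemma 4.4 (Key Lemma).** *Suppose that $h_0(a)\neq0$, and let $T=T_a(W)$.*

1. *We have*
$$C_0\otimes_ST=\{c\in C\otimes_ST\mid\zeta^\lambda c=0\text{ whenever }|\lambda|=L\}.$$
2. *The scalars $\kappa_j:=\binom{\mu_j+\alpha}{\alpha}$ are nonzero in $K$. There are a surjection $\pi:C_0\otimes_ST\to E_a\otimes_KW$ and an injection $\iota:E_a\otimes_KW\to C_0\otimes_ST$, natural in $W$, such that on $C_0\otimes_ST$*
$$\zeta^{\mu_j+\alpha}=\kappa_j\;\iota\circ(1\otimes b_j)\circ\pi\qquad(1\le j\le m).$$

*Proof.* All the operators $u_i$ and $N_i$ commute, so
$$\zeta^\lambda=\sum_{\gamma\le\lambda}\binom\lambda\gamma N^\gamma u^{\lambda-\gamma}.\tag{4.1}$$
By Lemmas 3.4 and 4.3, a term of (4.1) vanishes on $C_0\otimes_ST$ unless
$$|\gamma|\le\ell\quad\text{and}\quad\lambda-\gamma\in I.\tag{4.2}$$

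(1) Condition (4.2) implies $|\lambda|\le D+\ell<L$. This gives the inclusion "$\subseteq$".

Conversely, let $c$ belong to the right-hand side. Since $u_1,u_2$ are nilpotent on $C\otimes_ST$, the element $c$ is killed by a power of the ideal $(\zeta_1,\zeta_2,u_1,u_2)$. This ideal contains $J$, so a power of $f$ kills $c$. By Lemma 3.1, the image of $c$ in $\overline C\otimes_ST$ is zero, and hence $c\in C_0\otimes_ST$.

(2) The scalar $\kappa_j$ is a product of two binomial coefficients of the form $\binom{nq+e}{e}$ with $0\le e<q$. These are nonzero in characteristic zero. In characteristic $p$ they equal $1$, as one sees from the coefficient of $s^e$ in
$$(1+s)^{nq+e}=(1+s^q)^n(1+s)^e.$$

Now take $\lambda=\mu_j+\alpha$ and let $\gamma$ satisfy (4.2). Then $|\lambda-\gamma|\geq D$, so $\lambda-\gamma$ is a sink $\mu_i$. Comparing first coordinates gives
$$\gamma_1-\alpha_1=(j-i)q.$$
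Both $\gamma_1$ and $\alpha_1$ lie between $0$ and $\ell<q$. Hence $i=j$ and $\gamma=\alpha$. Only one term of (4.1) survives:
$$\zeta^{\mu_j+\alpha}=\kappa_jN^\alpha u^{\mu_j}.\tag{4.3}$$

Define $\pi$ and $\iota$ as the composites
$$\pi:\ C_0\otimes_ST\xrightarrow{1\otimes\mathrm{pr}}(C_0\otimes_SK_a)\otimes_KW\xrightarrow{N^\alpha\otimes1}E_a\otimes_KW,$$
$$\iota:\ E_a\otimes_KW\hookrightarrow(C_0\otimes_SK_a)\otimes_KW\xrightarrow{1\otimes\mathrm{in}}C_0\otimes_ST.$$
The map $\pi$ is surjective. The map $\iota$ is injective because $(C_0)_{h_0}$ is free. Substituting $u^{\mu_j}=\mathrm{in}\circ b_j\circ\mathrm{pr}$ into (4.3) gives the claimed formula. ∎

**Example 4.5.** Continue Example 4.1, and suppose that $\alpha=(1,0)$ and $K$ has characteristic zero. On $C_0\otimes_ST$ we have
$$\zeta^{(2,4)}=u^{(2,4)}+2N_1u^{(1,4)}+4N_2u^{(2,3)}.$$
Here the desired map $u^{(2,4)}$ is mixed with maps ending at non-essential vertices. After one more factor $\zeta_1$, we get
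$$\zeta^{(3,4)}=u^{(3,4)}+3N_1u^{(2,4)}+4N_2u^{(3,3)}=3N_1u^{(2,4)},$$
because $(3,4)$ and $(3,3)$ lie outside the staircase.

### 4.3. Compression of the dual family

Since $X^\vee$ is infinite-dimensional, we cannot use $X^\vee\otimes_A-$ as a pp-sort. The Key Lemma involves only polynomials of degree at most $L$, and this lets us replace $X^\vee$ by finite-dimensional submodules.

**Lemma 4.6.** *There are finite-dimensional right $A$-submodules $V\subseteq V'\subseteq V''$ of $X^\vee$ with $z^\lambda V\subseteq V'$ for all $|\lambda|\le L$, and a nonzero multiple $h$ of $h_0$, such that the following hold whenever $h(a)\neq0$ and $T$ is local at $a$.*

1. *The image of $V\otimes_A\Phi T\to C\otimes_ST$ contains $C_0\otimes_ST$.*
2. *The map $V''\otimes_A\Phi T\to C\otimes_ST$ is injective on the image of $V'\otimes_A\Phi T$.*

*Proof.* As $A$ is finite-dimensional, $X^\vee$ is the directed union of its finite-dimensional right $A$-submodules $U$. Hence $C$ is the directed colimit of the finitely generated $S$-modules $U\otimes_AX$.

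Since $C_0$ is finitely generated over $S$, we can choose $V$ so that the image of $V\otimes_AX$ in $C$ contains $C_0$. This gives (1). Put
$$V':=\sum_{|\lambda|\le L}z^\lambda V,$$
and let $C'$ be the image of $V'\otimes_AX$ in $C$.

The kernel of $V'\otimes_AX\to C'$ is finitely generated over $S$. It therefore maps to zero in $V''\otimes_AX$ for some finite-dimensional submodule $V''\supseteq V'$. We obtain maps
$$V'\otimes_AX\twoheadrightarrow C'\longrightarrow V''\otimes_AX\longrightarrow C,$$
in which the composite of the last two is the inclusion.

By Lemma 2.6, choose a nonzero multiple $h$ of $h_0$ such that $(C/C')_h$ is free. Then $C'\otimes_ST\to C\otimes_ST$ is injective. The modules $V'\otimes_A\Phi T$ and $C'\otimes_ST$ have the same image in $V''\otimes_A\Phi T$, so (2) follows. ∎

None of $q$, $L$, $V$, $V'$, $V''$ and $h$ depends on $a$. Since $K$ is infinite, we may now fix $a\in K^2$ with $h(a)\ne0$.

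## 5. Interpretation of module categories

For $|\lambda|\le L$, multiplication by $\zeta^\lambda$ is a homomorphism of right $A$-modules $V\to V''$ with image in $V'$. For an arbitrary $A$-module $Y$, put
$$Q(Y):=V''\otimes_AY,\qquad Z(Y):=\bigcap_{|\lambda|=L}\ker\bigl(\zeta^\lambda\otimes1:V\otimes_AY\to Q(Y)\bigr).$$
Define
$$P_{b_j}:=\kappa_j^{-1}\,\zeta^{\mu_j+\alpha}\otimes1:\ Z(Y)\to Q(Y),$$
and extend this linearly to a map $P_b$ for each $b\in B$.

We give $B\otimes_KZ(Y)$ the $B$-action by left multiplication, and $\operatorname{Hom}_K(B,Q(Y))$ the action $(b\phi)(b')=\phi(b'b)$.

**Definition 5.1.** Let $H(Y)$ be the image of the map
$$\Theta_Y:B\otimes_KZ(Y)\to\operatorname{Hom}_K(B,Q(Y)),\qquad\Theta_Y(b\otimes v)(b'):=P_{b'b}(v).$$
For a $B$-module $W$, let $F(W):=\Phi(T_a(W))$.

**Lemma 5.2.** *The functor $H:\operatorname{Mod}A\to\operatorname{Mod}B$ is an interpretation functor. The functor $F$ is given by tensoring with a finite-dimensional $A$-$B$-bimodule that is free over $B$.*

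*Proof.* The map $\Theta_Y$ is natural in $Y$. It is $B$-linear because
$$\Theta_Y(b''b\otimes v)(b')=P_{b'b''b}(v)=\Theta_Y(b\otimes v)(b'b'').$$
By Subsection 2.2, $Q$ and $Z$ are pp-sorts and the $P_b$ are definable maps. In the chosen basis of $B$, $\Theta$ is a definable map $Z^m\to Q^m$, and $B$ acts on $Q^m$ by matrices over $K$. This proves the first claim.

For the second, $T_a(W)\cong T_a(B)\otimes_BW$, and $T_a(B)$ is free of finite rank over $B$. Since $X$ is free of finite rank over $S$, the bimodule $X\otimes_ST_a(B)$ is also free of finite rank over $B$. ∎

**Theorem 5.3.** *Let $A$ be a wild finite-dimensional algebra over an infinite field, or more generally one with a separating family. There is an integer $\rho\geq1$ with the following property. For every finite-dimensional algebra $B$, there are an exact functor $F:\operatorname{Mod}B\to\operatorname{Mod}A$ preserving finite-dimensionality and an interpretation functor $H:\operatorname{Mod}A\to\operatorname{Mod}B$ such that*
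$$HF(W)\cong W^\rho$$
*naturally in the $B$-module $W$.*

*Proof.* We take $\rho$ from Definition 3.3, which does not involve $B$, and $F,H$ from Definition 5.1. Put $T=T_a(W)$ and $Y=\Phi T$. Let
$$\theta:V\otimes_AY\to C\otimes_ST,\qquad\theta'':Q(Y)\to C\otimes_ST$$
be induced by the inclusions into $X^\vee$. For $|\lambda|\le L$ we have
$$\theta''\circ(\zeta^\lambda\otimes1)=\zeta^\lambda\circ\theta.\tag{5.1}$$
The maps $\zeta^\lambda\otimes1$ take values in the image $Q'$ of $V'\otimes_AY$ in $Q(Y)$. By Lemma 4.6(2), $\theta''$ is injective on $Q'$.

Thus (5.1) and Lemma 4.4(1) give
$$Z(Y)=\theta^{-1}(C_0\otimes_ST).$$
By Lemma 4.6(1), $\theta$ maps $Z(Y)$ onto $C_0\otimes_ST$. By (5.1) and Lemma 4.4(2), we have on $Z(Y)$
$$\theta''\circ P_b=\iota\circ(1\otimes b)\circ\pi\circ\theta\qquad(b\in B).\tag{5.2}$$

Let $\theta''_*:\operatorname{Hom}_K(B,Q(Y))\to\operatorname{Hom}_K(B,C\otimes_ST)$ be composition with $\theta''$. It is $B$-linear, and it is injective on $H(Y)\subseteq\operatorname{Hom}_K(B,Q')$. By (5.2), the map $\theta''_*\Theta_Y$ factors as
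$$B\otimes_KZ(Y)\longrightarrow E_a\otimes_KW\longrightarrow\operatorname{Hom}_K(B,C\otimes_ST).$$
The first map sends $b\otimes v$ to $(1\otimes b)\pi\theta(v)$. It is surjective because $\pi\theta$ is surjective on $Z(Y)$. The second map sends $x$ to the function $b'\mapsto\iota((1\otimes b')x)$. It is injective, as evaluation at $b'=1$ shows.

Both maps are $B$-linear and natural in $W$. Therefore $H(Y)\cong E_a\otimes_KW$ naturally, and $\dim E_a=\rho$ by Lemma 3.4. ∎

A *definable subcategory* is a class of modules closed under products, directed colimits and pure submodules. Call an interpretation functor $\operatorname{Mod}A\to\operatorname{Mod}B$ *generating* if its image lies in no proper definable subcategory. Gregory and Prest [11] proved that, over an algebraically closed field, if such a functor exists and $A$ is tame, then $B$ is tame. Combining this with Theorem 5.3 gives the following.

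**Corollary 5.4.** *For a finite-dimensional algebra $A$ over an algebraically closed field, the following are equivalent.*

1. *$A$ is wild.*
2. *For every finite-dimensional algebra $B$, there is a generating interpretation functor $\operatorname{Mod}A\to\operatorname{Mod}B$.*
3. *There is such a functor when $B$ is the path algebra of the Kronecker quiver with three arrows.*

*Proof.* Definable subcategories are closed under direct summands, so Theorem 5.3 gives (1)⇒(2). The implication (2)⇒(3) is trivial. The algebra in (3) is wild and hence not tame. By the quoted result, (3) implies that $A$ is not tame, so $A$ is wild by Drozd's theorem. ∎

## 6. Undecidability

First-order sentences do not detect the multiplicity $\rho$.

**Proposition 6.1.** *In the setting of Theorem 5.3, a sentence $\sigma$ holds in all $B$-modules if and only if $\sigma^H$ holds in all $A$-modules. The same is true for finite-dimensional modules.*

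*Proof.* The "only if" direction follows from (2.2). Conversely, suppose that $\sigma^H$ holds in all $A$-modules. Applying (2.2) to $F(W)$ shows that $\sigma$ holds in $W^\rho$ for every $W$.

By the Baur–Monk theorem [17, Chapter 2], two modules satisfy the same sentences if, for every pp-sort, its values on them have the same finite cardinality or are both infinite. These values are vector spaces over the infinite field $K$, so each is zero or infinite. A pp-sort vanishes on $W$ exactly when it vanishes on $W^\rho$. Hence $\sigma$ holds in $W$.

The same proof applies to finite-dimensional modules, since $F$ and $H$ preserve finite-dimensionality. ∎

We use two results on groups.

- **(G1)** There is a finitely presented group in which the set of words representing the identity is not recursive (Novikov–Boone; see [3]).
- **(G2)** There is a finitely presented group in which the set of words that are trivial in every finite quotient is not recursive (Slobodskoi [20]; see [4, Section 2] for this form).

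The complement of the set in (G2) is recursively enumerable, by searching through finite quotients. So that set is not itself recursively enumerable.

The next theorem is stated for a finite sublanguage. It therefore does not depend on any effective presentation of $K$.

**Theorem 6.2.** *Let $A$ be a wild finite-dimensional algebra over an infinite field. There is a finite subset $A_0\subset A$ such that, among the sentences with scalars in $A_0$,*

1. *the set of those true in all $A$-modules is not recursive, and*
2. *the set of those true in all finite-dimensional $A$-modules is not recursively enumerable.*

*Proof.* Let $G=\langle g_1,\dots,g_n\mid r_1,\dots,r_s\rangle$ be a finitely presented group. Let $B$ be the path algebra of the quiver with two vertices and $n+1$ parallel arrows $y_0,\dots,y_n$. A $B$-module consists of two spaces and linear maps $y_i:W_0\to W_1$.

For a word $w$ in the $g_i^{\pm1}$, let $\sigma_w$ be the following sentence:

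> If all the maps $y_i:W_0\to W_1$ are bijective, and the automorphisms $g_i:=y_0^{-1}y_i$ of $W_0$ satisfy $r_1=\dots=r_s=1$, then they satisfy $w=1$.

This is a first-order sentence, computable from $w$, whose scalars are the two vertex idempotents and the arrows. A module satisfying its hypothesis gives a representation of $G$ on $W_0$. Every representation of $G$ arises in this way, with $W_1=W_0$ and $y_0=\mathrm{id}$.

Choose $H$ as in Theorem 5.3. The sentences $\sigma_w^H$ are computable from $w$ and use only finitely many scalars from $A$. By Proposition 6.1, $\sigma_w^H$ holds in all $A$-modules if and only if $w$ acts trivially in every representation of $G$. The regular representation shows that this happens exactly when $w=1$ in $G$. Taking $G$ as in (G1) proves (1).

Likewise, $\sigma_w^H$ holds in all finite-dimensional $A$-modules if and only if $w$ acts trivially in every finite-dimensional representation of $G$. This is equivalent to $w$ being trivial in every finite quotient. Indeed, each finite quotient has a faithful finite-dimensional representation, and each finitely generated linear group is residually finite by Malcev's theorem [15]. Taking $G$ as in (G2) proves (2).

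Finally, let $A_0$ be the union of the finite sets of scalars used for the two groups. ∎

Together with Drozd's theorem, this gives the following.

**Corollary 6.3.** *Let $A$ be a finite-dimensional algebra over an algebraically closed field. If the theory of all $A$-modules, or that of all finite-dimensional $A$-modules, is decidable, then $A$ is tame (possibly representation-finite).*

**Remark 6.4.** The infinitude of $K$ is used to find rational points outside the zero sets of $h_0$ and $h$, and in Proposition 6.1. The first use is the obstacle to applying this proof over finite fields.
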